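\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\sh{s_{\mathrm{hom}}}
\def\eps{\varepsilon}
\def\dd{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cro}{cr}

\title{A homogenization result for rhombus tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the tilings of a large planar region by parallelograms with $D$ prescribed edge directions. For every $D$ we prove a large deviation principle for the height function. The rate is an integral functional whose density is given by a cell formula. For $D\ge4$, which includes the octagonal and the Penrose rhombi, the gradient of the height function ranges in a nonconvex set, and the usual ways of gluing two tilings fail. We glue along shortest paths in the symmetric group. As an application, we show that $n^{-2}\log B_n$ converges, where $B_n$ is the number of simple arrangements of $n$ pseudolines.
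\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study tilings by parallelograms whose edges are drawn from a fixed list $v_1,\dots,v_D$ of vectors in the plane. As the tiled region grows, we ask how many tilings it has and what a typical one looks like.

A tiling is encoded by a height function with values in $\R^D$. Consider a region of size $N$ whose rescaled shape is close to a domain $\Omega$. We prove that the number of its tilings with rescaled height function close to a given map $h$ is $\exp(N^2\cS(h)+o(N^2))$, where
\begin{equation}\label{S}
\cS(h)=\int_\Omega \sh(\nabla h(x))\dd x
\end{equation}
and $\sh$ is defined by a cell formula. Section~\ref{sec:math} describes the setting, and the result is Theorem~\ref{main}.

For $D=3$ the tiles are lozenges. The cases $D=4$ and $D=5$ are the random tiling models of octagonal and decagonal quasicrystals. The physical theory of these models postulates an entropy density that depends on $\nabla h$, see \cite{He}, and the resulting variational principle is used to explain the influence of boundary conditions \cite{DMB,WDMB}. We know of no proof of this principle for any $D\ge4$.

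The closest rigorous result is the theorem of Cohn, Kenyon and Propp \cite{CKP} on dominoes and lozenges, extended in \cite{KOS,Sh,LT} to large classes of random surfaces. In those works the height is scalar, and configurations are glued by taking maxima and minima. Beyond the scalar case, variational principles are available for tree-valued heights \cite{MT}, for dimers in $\Z^3$ \cite{CSW}, and for vector-valued gradient models with polynomial growth \cite{KL}. They do not cover our model, where all $2\times2$ minors of $\nabla h$ are constrained to be nonnegative. For $D\ge4$ this constraint is not convex.

The same difficulty arises in a classical counting problem. Let $B_n$ be the number of simple arrangements of $n$ pseudolines, or equivalently of rhombus tilings of a regular $2n$-gon with unit sides. Knuth \cite{Kn} showed that $\log B_n$ has order $n^2$. For large $n$, the ratio $n^{-2}\log_2B_n$ is at least $0.2721$ by \cite{CDFS} and at most $0.6571$ by \cite{FV}. To our knowledge, its convergence was open. We prove it in Theorem~\ref{knuth}.

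Our method comes from the work of Davoli, Gavioli and Pagliari \cite{DGP} on homogenization in finite plasticity. Their fields take values in a subset of $\mathsf{SL}(3)$, so they cannot be glued by convex combinations. They obtain the \emph{fundamental estimate} by following shortest paths in the group, and by bounding the length of these paths with the distance in the ambient space. The limiting density is then found by freezing the slowly varying field.

We take the same steps with the symmetric group and its word metric in place of the Finsler manifold $\mathsf{SL}(3)$. The boundary of a patch of tiles determines a matching of finitely many points. If two height functions are close on the boundary of a square of side $L$, we show that the two matchings are joined by a path of length $o(L^2)$. In \cite{DGP}, geodesic convexity keeps the path admissible. Here we lift the path to the tilings one step at a time, removing a double crossing whenever one appears. This move is classical, being the deletion property of Coxeter groups \cite{BB}. It can displace a long row of tiles, so it is not local. We show that it nevertheless costs only a bounded amount of entropy per step, up to a logarithm of the density of steps. Once the fundamental estimate is available, the final covering argument follows the pattern of \cite{CKP}.

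We do not compute $\sh$ or the limit of $n^{-2}\log B_n$, and we do not show that the maximizer of $\cS$ is unique.

\subsection*{Outline}
Section~\ref{sec:math} contains the assumptions and the statements. In Section~\ref{sec:pre} we recall the duality between tilings and arrangements of curves, and we introduce the metric on matchings. Section~\ref{sec:hom} contains the proof of Theorem~\ref{main}, followed by its consequences for partition functions and pseudolines.

\section{Mathematical setting and results}\label{sec:math}

For $a,b\in\R^2$ we write $a\wedge b=\det(a,b)=a^\perp\cdot b$. We fix $D\ge2$ and vectors with
\[
v_i\wedge v_j>0\qquad\text{for }1\le i<j\le D .
\]
Any list of pairwise nonparallel vectors takes this form after a relabeling and changes of sign. Let $\pi\colon\R^D\to\R^2$ be the linear map with $\pi e_i=v_i$. The constants $c,C>0$ may depend on the $v_i$ and on the domain $\Omega$ below.

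A \emph{tile} is a translate of $[0,1]v_i+[0,1]v_j$ with $i<j$. A \emph{region} is a closed polygon $R$ bounded by a simple path with steps $\pm v_i$. We denote by $\cT(R)$ the set of its edge-to-edge tilings. The \emph{height function} $h_T\colon R\to\R^D$ of $T\in\cT(R)$ is continuous, is affine on each tile, increases by $e_i$ along each edge $v_i$, and satisfies $\pi h_T(x)=x$. It is unique up to a constant in $\ker\pi$, which we fix once for each region. Then $h_T|_{\partial R}$ does not depend on $T$.

Denoting by $F_i\in\R^2$ the rows of a matrix $F$, we have $\nabla h_T\in\cA$ almost everywhere, where
\[
\cA=\{F\in\R^{D\times2}:\ \pi F=I,\ F_i\wedge F_j\ge0\text{ for all }i<j\}.
\]

We consider a sequence of regions $R_N$, each admitting a tiling, under the following assumptions.
\begin{enumerate}[label=\textbf{R\arabic*:},ref={R\arabic*}]
\item\label{R1} There are a bounded, simply connected Lipschitz domain $\Omega$ and homeomorphisms $\Phi_N\colon\overline\Omega\to N^{-1}R_N$ that converge uniformly to the identity.
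\item\label{R2} For $T\in\cT(R_N)$ let $u_T(x)=N^{-1}h_T(N\Phi_N(x))$. The boundary values $u_T|_{\partial\Omega}$ converge uniformly to a map $b$.
\end{enumerate}
The maps $\Phi_N$ only serve to place all height functions on one domain. The boundary of $R_N$ is prescribed edge by edge, and we assume no nondegeneracy of $b$. In particular, frozen zones are allowed. The admissible macroscopic states form the set
\[
\cA_b=\{h\in W^{1,\infty}(\Omega;\R^D):\ \nabla h\in\cA\text{ a.e.},\ h=b\text{ on }\partial\Omega\},
\]
endowed with the uniform norm.

The cell formula is best expressed in terms of curves. A \emph{matching} $M$ with $m$ chords is a partition of $\{1,\dots,2m\}$ into pairs. We place these points in order on the boundary of a disc. An \emph{arrangement} of $M$ joins each pair by a simple curve, called a \emph{chord}, so that two chords meet at most once, in a crossing, and no three meet. We let $Z(M)$ be the number of arrangements of $M$, up to homeomorphisms of the disc that fix the endpoints.

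If a tiling $T$ covers a square $Q$, the midlines of its tiles form an arrangement in $Q$, see Subsection~\ref{sec:dual}. We write $Z(T,Q)=Z(M)$, where $M$ is the matching of this arrangement. Informally, $Z(T,Q)$ counts the ways of retiling $Q$ while its surroundings are kept fixed. Finally, for every $F\in\cA$ there is a tiling $T_F$ of the plane such that $h_{T_F}(x)-Fx$ is bounded, see Example~\ref{straight}.

\begin{theorem}\label{main}
For every $F\in\cA$ the limit
\begin{equation}\label{cell}
\sh(F)=\lim_{L\to\infty}\frac1{L^2}\log Z(T_F,Q_L)
\end{equation}
exists. It does not depend on the choice of $T_F$ or of the squares $Q_L$ of side $L$, and $|\sh(F)-\sh(F')|\le C|F-F'|^{1/4}$.

Assume \ref{R1}--\ref{R2}, and let $\cT_N(h,\delta)=\{T\in\cT(R_N):\|u_T-h\|_\infty<\delta\}$. Then, for every $h\in\cA_b$,
\[
\lim_{\delta\to0}\liminf_{N\to\infty}\frac{\log\#\cT_N(h,\delta)}{N^2}
=\lim_{\delta\to0}\limsup_{N\to\infty}\frac{\log\#\cT_N(h,\delta)}{N^2}=\cS(h).
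\]
\end{theorem}

\begin{coro}\label{cor}
Assume \ref{R1}--\ref{R2}.
\begin{enumerate}[label=(\roman*)]
\item The functional $\cS$ attains its maximum on $\cA_b$, and $N^{-2}\log\#\cT(R_N)\to\max_{\cA_b}\cS$.
\item If $T$ is uniformly distributed in $\cT(R_N)$, then $u_T$ satisfies a large deviation principle in $C(\overline\Omega;\R^D)$ with speed $N^2$. The rate is $\max\cS-\cS$ on $\cA_b$ and $+\infty$ elsewhere. In particular, the distance of $u_T$ from the set of maximizers tends to zero in probability.
\end{enumerate}
\end{coro}

In our last result the number of directions is unbounded. With a matching $M$ with $n$ chords we associate the probability measure
\[
\mu_M=\frac1n\sum_{\{p,q\}\in M,\ p<q}\delta_{(p/2n,\,q/2n)} .
\]

\begin{theorem}\label{knuth}
Let $M_n$ be matchings with $n$ chords such that $\mu_{M_n}$ converges weakly to $\mu$. Then $n^{-2}\log Z(M_n)$ converges to a finite limit that depends only on $\mu$. In particular, $\beta=\lim_nn^{-2}\log B_n$ exists. Moreover,
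\[
|\beta-D^{-2}S_D|\le C\,\frac{\log D}{D},
\]
where $C$ is an absolute constant and $S_D$ is the maximum in Corollary~\ref{cor} for the regions $R_N=N\sum_{i=1}^D[0,1]v_i$.
\end{theorem}

Here $B_n=Z(M)$ for the matching that joins $j$ to $n+j$. More generally, if $w$ is a permutation and $M$ joins $j$ to $2n+1-w(j)$, then $Z(M)$ is the number of commutation classes of reduced words of $w$, see \cite{El}. Thus this number has an exponential growth rate along every sequence of permutations that converges to a permuton.

\section{Preliminaries}\label{sec:pre}

\subsection{Tilings and arrangements}\label{sec:dual}

The facts in this subsection go back to \cite{dB,Ke,El}. We include short proofs of the versions that we need.

A \emph{diagram} is defined like an arrangement, except that its curves may cross themselves and each other any finite number of times. Let $\cro(M)$ be the number of pairs of chords of $M$ whose endpoints interlace. Such chords must cross. Hence
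\begin{equation}\label{minimal}
\text{a diagram of $M$ is an arrangement if and only if it has $\cro(M)$ crossings.}
\end{equation}
An arrangement and the boundary of the disc form a connected plane graph. This graph is determined by $M$ and by the order in which each chord meets the others, because the sign of each crossing is determined by $M$. In particular, deleting a \emph{trivial} chord, that is, one with neighboring endpoints, does not change $Z(M)$.

The next lemma is a form of Levi's enlargement lemma.

\begin{lemma}\label{levi}
Given an arrangement and two new boundary points, one can add a chord joining them and obtain an arrangement.
\end{lemma}

\begin{proof}
Join the points by a simple curve $\gamma$ with the least number of crossings. Suppose that $\gamma$ meets a chord $\alpha$ twice, and take two such crossings that are consecutive along $\gamma$. The arcs of $\alpha$ and $\gamma$ between them form a Jordan curve. A chord that crosses the first arc does so once, so it crosses the second too. Rerouting $\gamma$ alongside the arc of $\alpha$ and erasing loops saves at least two crossings, a contradiction.
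\end{proof}

Let $T$ be a tiling and $h=h_T$. In each tile, draw the two segments that join the midpoints of opposite edges. The segments that meet edges parallel to $v_i$ form curves, which we call \emph{midlines of color $i$}. They are the components of the sets $\{h_i=\lambda\}$, where the \emph{level} $\lambda$ ranges in a coset of $\Z$.

We orient a midline of color $i$ so that it moves in the directions $v_k$, $k>i$, and $-v_k$, $k<i$. If $p$ precedes $q$ on it, then
\begin{equation}\label{drift}
v_i\wedge(q-p)\ge c\,|q-p|.
\end{equation}
Along it, $h_k$ is nondecreasing for $k>i$ and nonincreasing for $k<i$, and $h_i$ is larger on its right than on its left. It follows that the midlines form an arrangement.

\begin{lemma}\label{duality}
Let $T\in\cT(R)$, and let $M$ be the matching of its midlines. Every arrangement of $M$ is the arrangement of midlines of exactly one tiling of $R$.
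\end{lemma}

\begin{proof}
Give each chord the color and orientation it has in $T$. Assign to each face a point of $\R^D$, starting from one boundary value of $h_T$ and adding $e_i$ whenever a chord of color $i$ is crossed from left to right. The boundary faces receive the heights of the vertices of $\partial R$. These are distinct, so the dual complex is a quadrangulated disc.

The crossing pairs and their signs are the same as in $T$. Hence $\pi$ sends the four faces around each crossing to the vertices of a tile, with positive orientation. We obtain a map of the disc that preserves orientation on each quadrilateral and sends the boundary homeomorphically onto $\partial R$. By degree theory it is a homeomorphism onto $R$, so it defines a tiling. Any tiling with these midlines has the same vertex heights, which proves uniqueness.
\end{proof}

All squares below are closed, parallel to the axes, and in general position. By this we mean that their boundary contains no vertex, edge midpoint or center of a tile, and that their corners lie on no midline. Almost every translate of a square has this property for all tilings of a given region.

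If $T$ covers a square $Q$, the components of the intersections of its midlines with $Q$ form an arrangement in $Q$. An arc of $\partial Q$ of length $t\ge1$ contains at most $Ct$ of its endpoints.

\begin{lemma}\label{replace}
Let $T$ cover the disjoint squares $Q_1,\dots,Q_m$.
\begin{enumerate}[label=(\roman*)]
\item If they lie in the interior of a square $Q$ covered by $T$, then $Z(T,Q)\ge\prod_aZ(T,Q_a)$.
\item Suppose that $T\in\cT(R)$, and that the $Q_a$ lie in the interior of $R$, have sides at most $\ell$, and are at mutual distance at least a suitable $C_0$. Then at least $\prod_aZ(T,Q_a)$ tilings $T'\in\cT(R)$ satisfy $\|h_{T'}-h_T\|_\infty\le C(\ell+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace the arrangement in each $Q_a$ by any other with the same matching. This changes neither the global matching nor the number of crossings, so the result is an arrangement by \eqref{minimal}. The number of crossings on each piece of a chord is also unchanged. We can therefore read the local orders of crossings from the global ones, and different choices give different arrangements. This proves (i).

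For (ii), apply Lemma~\ref{duality}. A crossing outside the squares can be reached from $\partial R$ by a path that avoids them. Hence its tile keeps its position and its heights. Every point of $R$ is joined to such a tile, or to $\partial R$, by a segment in $R$ of length at most $C(\ell+1)$. The bound follows since height functions have bounded gradient.
\end{proof}

\begin{example}[Straight tilings]\label{straight}
We recall the grid construction of \cite{dB}. Given $F\in\cA$ and a generic $\theta\in[0,1]^D$, draw the lines $\{F_i\cdot x\in\theta_i+\Z\}$ for all $i$ with $F_i\neq0$. Since $F$ has rank two, the faces have bounded diameter. Assign to the face containing $x$ the point $\lfloor Fx-\theta\rfloor\in\Z^D$.

As in Lemma~\ref{duality}, each crossing yields a positively oriented tile. Since $\pi F=I$, the resulting map of the plane is at bounded distance from the identity, and so it has degree one. It defines a tiling $T_F$ with $|h_{T_F}(x)-Fx|\le C$.
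\end{example}

\subsection{Admissible maps}

Let $F\in\cA$. Applying the identity $\pi F=I$ to the vector $F_i^\perp$ gives $F_i^\perp=\sum_j(F_i\wedge F_j)v_j$. Therefore
\begin{equation}\label{cone}
v_i\cdot F_i=\sum_j(v_i\wedge v_j)(F_i\wedge F_j)\ge c\,|F_i| .
\end{equation}
Since $\sum_iv_i\cdot F_i=2$, the set $\cA$ is compact. It is not convex if $D\ge4$. Indeed, let $F$ be the average of the gradients on a tile with edges $v_1,v_2$ and on a tile with edges $v_3,v_4$. Then $F_1\wedge F_4$ is a negative multiple of $v_2\wedge v_3$.

\begin{lemma}\label{compact}
The maps in $\cA_b$ are equi-Lipschitz on $\overline\Omega$, and $\cA_b$ is compact. If $T_N\in\cT(R_N)$, every subsequence of $u_{T_N}$ has a further subsequence that converges uniformly to an element of $\cA_b$.
\end{lemma}

\begin{proof}
The condition $\nabla h\in\cA$ is preserved by locally uniform convergence, because $\cA$ is bounded and minors are weakly$^*$ continuous. Since $\Omega$ is Lipschitz, the first claims follow.

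By \ref{R1} and degree theory, every compact subset of $\Omega$ eventually lies in $N^{-1}R_N$. This gives locally uniform convergence of a subsequence. Now let $x$ be within distance $\rho$ of $\partial\Omega$, and let $\Phi_N(y)$ be a boundary point of $N^{-1}R_N$ nearest to $\Phi_N(x)$. Then $|x-y|\le\rho+o(1)$ and $|u_{T_N}(x)-b(y)|\le C\rho+o(1)$. Hence the convergence is uniform and the limit equals $b$ on $\partial\Omega$.
\end{proof}

By \eqref{cone}, the component $h_i$ of a map $h\in\cA_b$ is nondecreasing along all directions in an open cone around $v_i$. This holds on segments in $\Omega$. It also holds on segments in $\overline\Omega$, because short pieces of them can be translated into $\Omega$. The next lemma shows that, for such functions, the boundary values determine how the superlevel sets connect boundary points.

\begin{lemma}\label{transfer}
Let $U$ be a bounded Lipschitz domain. Let $f,g\in C(\overline U)$ be nondecreasing in a direction $v$ along all segments in $\overline U$, with $|f-g|\le\delta$ on $\partial U$. If $p,q\in\partial U$ lie on a continuum in $\{f\ge\lambda\}$, then they lie on a continuum in $\{g\ge\lambda-\delta\}$. The same holds for $\{f\le\lambda\}$ and $\{g\le\lambda+\delta\}$.
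\end{lemma}

\begin{proof}
For $x\in\overline U$, let $\Sigma(x)$ be the set of points $y=x+tv$, $t\ge0$, such that the segment $[x,y]$ lies in $\overline U$ and meets $\partial U$. It is a nonempty compact segment, and the graph of $\Sigma$ is closed. If $K$ is the given continuum, it follows that $\bigcup_{x\in K}\Sigma(x)$ is compact and connected. This set contains $p$ and $q$.

For $x\in K$, $y\in\Sigma(x)$ and $z\in[x,y]\cap\partial U$, we have
\[
g(y)\ge g(z)\ge f(z)-\delta\ge f(x)-\delta\ge\lambda-\delta .
\]
For the last claim, change the signs of $f$, $g$ and $v$.
\end{proof}

We shall combine the lemma with the following observation. Disjoint chords cut a disc into pieces whose adjacency graph is a tree. Thus, if $\lambda$ is a level of the midlines of color $i$, then
\begin{equation}\label{separate}
\text{two continua in $\{h_i<\lambda\}$ and $\{h_i>\lambda\}$ are separated by a chord of level $\lambda$.}
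\end{equation}

\subsection{Metric structure on matchings}

The symmetric group on $2m$ points acts on the matchings with $m$ chords. We let $d(M,M')$ be the least number of exchanges of neighboring points that turn $M$ into $M'$. If a permutation with $r$ inversions sends $M$ to $M'$, then $d(M,M')\le r$. The next lemma bounds this distance by coarse data. It is the counterpart of the comparison between the Finsler and the Euclidean distance in \cite{DGP}.

\begin{lemma}\label{sorting}
Let $M,M'$ have at most $m$ chords each. Split the endpoints of each into $k$ consecutive groups, possibly empty, of at most $\kappa$ points. Fix $k_0\ge1$, and call a pair of groups \emph{far} if their cyclic distance is at least $k_0$. Let $n_{ab}$ and $n'_{ab}$ count the chords between the groups $a<b$, and set
\[
t=\frac1m\Big(k_0\kappa+\sum_{a,b\text{ far}}|n_{ab}-n'_{ab}|\Big).
\]
Then there are matchings $\widehat M,\widehat M'$ that coincide after the deletion of some trivial chords and satisfy $d(M,\widehat M)+d(M',\widehat M')\le Ctm^2$. The constant $C$ is absolute.
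\end{lemma}

\begin{proof}
For each far pair, retain $\min\{n_{ab},n'_{ab}\}$ chords in both matchings and give them common labels. In each group, sort the retained endpoints by their labels. Place the two endpoints of every other chord next to each other, at the end of the group of its first endpoint. This defines $\widehat M$ and $\widehat M'$.

Call an endpoint exceptional if it moves by $k_0$ groups or more in the linear order. Its chord is either a surplus chord of a far pair, or joins one of the first $k_0$ groups to one of the last $k_0$. So there are at most $Ctm$ exceptional endpoints, and they take part in at most $Ctm^2$ inversions. Two other endpoints can be inverted only if they start within $2k_0$ groups of each other. There are at most $Cmk_0\kappa$ such pairs.
\end{proof}

\section{Homogenization of rhombus tilings}\label{sec:hom}

\subsection{Fundamental estimate and cell formula}

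We first show that a shortest path of matchings can be lifted to the arrangements with a small loss of entropy.

\begin{proposition}\label{lift}
If $M,M'$ have $m$ chords and $d(M,M')=r\ge1$, then
\[
|\log Z(M)-\log Z(M')|\le Cr\log\Big(2+\frac{m^2}r\Big)
\]
with an absolute constant $C$.
\end{proposition}

\begin{proof}
Fix a shortest path $M=M^0,M^1,\dots,M^r=M'$. Each step exchanges neighboring endpoints of two different chords. Given an arrangement $X$ of $M$, we construct arrangements $X^j$ of $M^j$, starting from $X^0=X$.

Attach to $X^{j-1}$ a collar in which the two exchanged strands cross. We get a diagram of $M^j$ with $\cro(M^{j-1})+1$ crossings. If the two chords did not cross in $X^{j-1}$, this number is $\cro(M^j)$, and we call the diagram $X^j$. Otherwise they now cross twice. We then exchange their arcs between the two crossings and smooth both crossings. The matching is still $M^j$, and the number of crossings becomes $\cro(M^{j-1})-1=\cro(M^j)$. In both cases $X^j$ is an arrangement by \eqref{minimal}.

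We now bound the number of $X$ that lead to the same $X^r$. Let $\widetilde X$ be the diagram obtained from $X$ by attaching the $r$ collars, with no smoothing. The collars are fixed, so $\widetilde X$ determines $X$. Moreover, $X^r$ is obtained from $\widetilde X$ by smoothing
\[
k=\cro(M)+r-\cro(M')\le2r
\]
crossings. At each of them, draw a short \emph{bridge} between the two smoothed arcs. The bridges are disjoint and lie in faces of $X^r$. Contracting them to points gives back $\widetilde X$. Note that we need not record the order in which the smoothings were made.

The arrangement $X^r$ has $m+2\cro(M')\le m^2$ edges. There are at most $\binom{m^2+2k}{2k}$ ways to distribute the $2k$ ends of the bridges among these edges. There are $2^{2k}$ ways to choose the side of the edge at each end. Every face is a disc, so the bridges in it are determined by a noncrossing pairing of their ends. These pairings are encoded by one more bit per end. Hence
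\[
Z(M)\le2^{8r}\binom{m^2+4r}{4r}Z(M').
\]
The claim follows from $\binom nj\le(en/j)^j$ and from the symmetry of $d$.
\end{proof}

Every matching with $m$ chords is within distance $2m^2$ of one without crossings. Thus
\begin{equation}\label{growth}
0\le\log Z(M)\le Cm^2 .
\end{equation}
In the setting of Lemma~\ref{sorting}, two applications of Proposition~\ref{lift} give
\begin{equation}\label{coarse}
|\log Z(M)-\log Z(M')|\le Ct^{3/4}m^2 .
\end{equation}
Here we used $t\log(2+1/t)\le Ct^{3/4}$ for $t\le1$, and \eqref{growth} for $t>1$.

\begin{proposition}[Fundamental estimate]\label{FE}
Let $T$ and $T'$ cover a square $Q$ of side $L\ge1$. If $\delta\ge1/L$ and $\osc_{\partial Q}(h_T-h_{T'})\le\delta L$, then
\[
|\log Z(T,Q)-\log Z(T',Q)|\le C\delta^{1/4}L^2 .
\]
\end{proposition}

\begin{proof}
Both arrangements have at most $m=CL$ chords. By \eqref{growth} we may assume $\delta\le1$. Write $h=h_T$ and $h'=h_{T'}$, and add a constant to $h'$ so that $|h-h'|\le\delta L$ on $\partial Q$.

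Divide $\partial Q$ into $k=\lceil\delta^{-1/3}\rceil$ arcs of equal length. Each contains at most $\kappa=CL/k$ endpoints of either arrangement. By \eqref{drift} we can fix $k_0$, depending only on the $v_i$, with the following property: all chords of one color that join two given far arcs run in the same direction.

Fix far arcs $I,J$ and a color $i$. Let $n$ and $n'$ count the chords of color $i$ between $I$ and $J$ in $T$ and $T'$. We claim that
\begin{equation}\label{bundle}
n'\ge n-2\delta L-2 .
\end{equation}
We may assume $n\ge2$. The $n$ chords of $T$ are disjoint and equally oriented. No other chord of color $i$ separates two consecutive ones, since it would also join $I$ to $J$. Their levels are therefore $\lambda,\lambda+1,\dots,\lambda+n-1$ for some $\lambda$. Let $p^-,q^-$ be the endpoints of the lowest chord and $p^+,q^+$ those of the highest, with $p^\pm\in I$ and $q^\pm\in J$.

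By Lemma~\ref{transfer}, the points $p^-,q^-$ lie on a continuum in $\{h'_i\le\lambda+\delta L\}$. Likewise, $p^+,q^+$ lie on a continuum in $\{h'_i\ge\lambda+n-1-\delta L\}$. By \eqref{separate}, each level of $T'$ strictly between these two values provides a chord that separates $\{p^-,q^-\}$ from $\{p^+,q^+\}$. This chord has one endpoint between $p^-$ and $p^+$ and the other between $q^-$ and $q^+$. Hence it joins $I$ to $J$, and \eqref{bundle} follows.

By symmetry, $|n-n'|\le4\delta L$. Summing over colors and far pairs, we find that the parameter in Lemma~\ref{sorting} satisfies
\[
t\le C(k^{-1}+k^2\delta)\le C\delta^{1/3}.
\]
We conclude by \eqref{coarse}.
\end{proof}

\begin{proposition}\label{cellprop}
The first part of Theorem~\ref{main} holds. Moreover, let $F\in\cA$ and $\delta>0$. For all sufficiently large $L$, if $T$ covers a square $Q$ of side $L$ and $\osc_{\partial Q}(h_T-Fx)\le\delta L$, then
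\begin{equation}\label{frozen}
|L^{-2}\log Z(T,Q)-\sh(F)|\le C\delta^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Let $a(L)=\log Z(T_F,Q_L)$, so that $0\le a(L)\le CL^2$. The height functions of two translates of $T_F$ differ by a function of bounded oscillation. By Proposition~\ref{FE}, moving the square or changing the choice of $T_F$ alters $a(L)$ by $O(L^{7/4})$.

For $L\gg\ell$, the interior of $Q_L$ contains $\lfloor L/(\ell+1)\rfloor^2$ disjoint squares of side $\ell$. Lemma~\ref{replace}(i) then gives
\[
\liminf_{L\to\infty}\frac{a(L)}{L^2}\ge\frac{a(\ell)-C\ell^{7/4}}{(\ell+1)^2}.
\]
Taking the upper limit in $\ell$, we see that the limit \eqref{cell} exists. The H\"older estimate and \eqref{frozen} follow by applying Proposition~\ref{FE} to the pairs $T_F,T_{F'}$ and $T,T_F$.
\end{proof}

\subsection{Approximation of admissible maps}

We next show that every admissible map is approximated by tilings with the prescribed boundary. The idea is to select finitely many level curves of the map and to complete them to a full arrangement.

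\begin{proposition}\label{approx}
For every $h\in\cA_b$ there are $T_N'\in\cT(R_N)$ such that $u_{T_N'}\to h$ uniformly.
\end{proposition}

\begin{proof}
Fix $\eps>0$ and any tilings $T_N\in\cT(R_N)$. It suffices to find, within any subsequence, a further subsequence and tilings $T'_N$ with $\limsup\|u_{T'_N}-h\|_\infty\le C\eps$. By Lemma~\ref{compact} we may assume that $u_{T_N}\to g\in\cA_b$. We regard midlines as curves in $\overline\Omega$ by means of $\Phi_N$, and we divide their levels by $N$.

\smallskip\noindent\emph{Step 1: regular level curves.}
Fix a color $i$. For all but countably many $\lambda$, the set $\{h_i=\lambda\}$ has empty interior. We consider only these levels.

If $h_i$ took the value $\lambda$ at two nearby points whose difference lies in the cone of monotonicity, it would be constant on an open parallelogram. Hence $\{h_i=\lambda\}\cap\Omega$ is locally a uniformly Lipschitz graph over $v_i^\perp$, with $h_i>\lambda$ on one side and $h_i<\lambda$ on the other. Each component is an open arc on which $v_i\wedge x$ is strictly monotone, and it has two distinct endpoints on $\partial\Omega$. We call its closure a \emph{level curve of color $i$}. Outside a null set of levels, these curves have two further properties.

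First, every $h_k$ is monotone along them. Indeed, by the coarea formula, for almost every $\lambda$ the following holds at $\mathcal H^1$-almost every point of the level set: $h$ is differentiable, $\nabla h\in\cA$, and $\nabla h_i\ne0$. Orient the curve by increasing $v_i\wedge x$. By \eqref{cone}, its tangent is a positive multiple of $\nabla h_i^\perp$. The derivative of $h_k$ along the curve is thus a positive multiple of $\nabla h_i\wedge\nabla h_k$, whose sign is prescribed.

Second, they are \emph{stable} in the following sense. If the curve has level $\lambda$ and endpoints $p,q$, there are level curves of levels $\lambda^-<\lambda<\lambda^+$ whose endpoints $p^\pm,q^\pm$ enclose $p$ and $q$ in arbitrarily short arcs. To see this, choose countably many segments $\sigma\subset\Omega$ parallel to $v_i$ such that every level curve crosses the interior of one of them. The curves that cross a given $\sigma$ are disjoint and are ordered by their levels. Their endpoints are therefore monotone functions of the level, and these are continuous outside a countable set.

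We call a level curve \emph{regular} if it has both properties.

\smallskip\noindent\emph{Step 2: regular curves are matched by midlines.}
Let $\alpha$ be regular, with color $i$, level $\lambda$ and endpoints $p,q$. Take $\lambda^\pm,p^\pm,q^\pm$ as above. Since $g=h$ on $\partial\Omega$, Lemma~\ref{transfer} provides continua $K^\pm$ containing $p^\pm$ and $q^\pm$, with $g_i\le\lambda^-$ on $K^-$ and $g_i\ge\lambda^+$ on $K^+$.

Choose levels $\lambda_N\to\lambda$ of the midlines of color $i$. For large $N$, by \eqref{separate} and the uniform convergence of $u_{T_N}$, a midline of $T_N$ of level $\lambda_N$ separates $K^-$ from $K^+$. Its endpoints lie in the two short arcs. A diagonal argument yields midlines $\alpha_N$ of $T_N$, of color $i$, whose levels and endpoints converge to those of $\alpha$.

\smallskip\noindent\emph{Step 3: a finite skeleton.}
Since $\pi h(x)=x$, every open subset of $\Omega$ meets regular curves for a set of levels of positive measure. Choose regular curves $\alpha^1,\dots,\alpha^m$ whose union is $\eps$-dense in $\Omega$. For each $a$ and each color $k$ such that $h_k$ is not constant on $\alpha^a$, add finitely many regular curves of color $k$ that meet $\alpha^a$, at levels that are $\eps$-dense in $h_k(\alpha^a)$.

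We choose all these curves one at a time. When choosing one of color $k$, we avoid the following countable set of levels: the values of $h_k$ at earlier endpoints and crossings, and the values that $h_k$ takes on a whole subarc of an earlier curve. Then all endpoints are distinct and there are no triple points.Since $h_k$ is monotone on each earlier curve, that curve meets the new one at most once, and it does so in a crossing. The chosen curves thus form an arrangement $X$.

\smallskip\noindent\emph{Step 4: completion.}
For large $N$, the endpoints of the midlines associated with $X$ in Step~2 have the same cyclic order as those of $X$. Up to a homeomorphism of the disc, $X$ is then an arrangement of these chords of $T_N$. Insert the remaining chords of $T_N$ by Lemma~\ref{levi}. By Lemma~\ref{duality} we obtain a tiling $T_N'\in\cT(R_N)$. Its chords have the same colors and levels as in $T_N$, and the selected ones cross each other in the same order as in $X$.

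Let $x\in\alpha^a$. It lies between two consecutive crossings or endpoints of $\alpha^a$ in $X$. Choose a point $y_N$ between the corresponding ones on the midline $\alpha^a_N$ of $T'_N$. Let $k$ be different from the color of $\alpha^a$, and consider the nearest crossings with curves of color $k$, or endpoints, on the two sides of $x$. The values of $h_k$ there differ by at most $2\eps$. By monotonicity they enclose $h_k(x)$. Up to $o(1)$, they also enclose the $k$-th component of $u_{T'_N}(y_N)$. For the color of $\alpha^a$ itself, the levels converge. Hence
\[
|u_{T'_N}(y_N)-h(x)|\le C\eps+o(1).
\]
Applying $\pi$, we also get $|y_N-x|\le C\eps+o(1)$.

By Lemma~\ref{compact}, a subsequence of $u_{T'_N}$ converges uniformly to some $g'\in\cA_b$. The last two estimates give $|g'-h|\le C\eps$ on every $\alpha^a$. Both maps are $C$-Lipschitz and these curves are $\eps$-dense, so $\|g'-h\|_\infty\le C\eps$.
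\end{proof}

\subsection{Characterization of the limiting entropy}

We complete the proof of the main result by freezing the gradient on small squares.

\begin{proof}[Proof of Theorem~\ref{main}]
In view of Proposition~\ref{cellprop}, only the second part remains. Fix $h\in\cA_b$ and $\eta\in(0,1)$. Almost every point of $\Omega$ is a point of differentiability of $h$, with $\nabla h\in\cA$, and a Lebesgue point of $\sh(\nabla h)$. By Vitali's theorem there are finitely many disjoint squares $Q_a\subset\Omega$, of sides $\ell_a\le\eta$, and matrices $F_a\in\cA$ such that
\[
\Big|\Omega\setminus\bigcup_aQ_a\Big|\le\eta,\qquad
\osc_{Q_a}(h-F_ax)\le\eta\ell_a,\qquad
\Big|\sum_a\sh(F_a)\ell_a^2-\cS(h)\Big|\le C\eta .
\]
Let $Q_a^N$ be a translate of $NQ_a$, by a vector of length less than one, that is in general position for all tilings of $R_N$.

Put $\delta_0=\eta\min_a\ell_a$. For large $N$, every $T\in\cT_N(h,\delta_0)$ satisfies $\osc_{Q^N_a}(h_T-F_ax)\le C\eta\ell_aN$. By \eqref{frozen},
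\begin{equation}\label{local}
|\log Z(T,Q_a^N)-\sh(F_a)\ell_a^2N^2|\le C\eta^{1/4}\ell_a^2N^2
\qquad\text{for all }a .
\end{equation}

We first prove the upper bound. The \emph{frame} of $T$ is the set of its tiles that are not contained in the interior of any $Q_a^N$. For large $N$ it has at most $C\eta N^2$ tiles. It is connected through edges, because the tiles that meet $\partial Q^N_a$ form a closed chain. It also contains the tile at a fixed edge of $\partial R_N$. A depth-first traversal encodes the frame with a bounded number of choices per tile. Thus there are at most $e^{C\eta N^2}$ frames.

The frame determines the $O(N)$ colored endpoints on the boundaries of the squares. Chords of one color do not cross, so there are $e^{O(N)}$ possible matchings in the squares. Finally, the frame and the arrangements in the squares determine $T$. Together with \eqref{local}, this yields
\[
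\limsup_{N\to\infty}N^{-2}\log\#\cT_N(h,\delta_0)\le\cS(h)+C\eta^{1/4}.
\]

For the lower bound, fix $\delta>0$ and take $T'_N$ from Proposition~\ref{approx}. For large $N$ it satisfies \eqref{local}. Lemma~\ref{replace}(ii) gives at least $\prod_aZ(T'_N,Q_a^N)$ tilings $T\in\cT(R_N)$ with $\|u_T-h\|_\infty\le C\eta+o(1)$. If $\eta$ is small in terms of $\delta$, they belong to $\cT_N(h,\delta)$. Therefore
\[
\liminf_{N\to\infty}N^{-2}\log\#\cT_N(h,\delta)\ge\cS(h)-C\eta^{1/4}.
\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Convergence of partition functions}

It remains to deduce the other two statements of Section~\ref{sec:math}.

\begin{proof}[Proof of Corollary~\ref{cor}]
If $\|h'-h\|_\infty<\delta$, then $\cT_N(h',\delta)\subset\cT_N(h,2\delta)$. By Theorem~\ref{main}, $\cS$ is therefore upper semicontinuous. It attains its maximum on the nonempty compact set $\cA_b$.

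By Lemma~\ref{compact}, any open cover of $\cA_b$ contains $u_T$ for all $T\in\cT(R_N)$ once $N$ is large. Let $E\subset C(\overline\Omega;\R^D)$ be closed. We cover $E\cap\cA_b$ by finitely many small balls, and the rest of $\cA_b$ by the complement of $E$. Theorem~\ref{main} then gives
\[
\limsup_{N\to\infty}N^{-2}\log\#\{T:u_T\in E\}\le\sup_{E\cap\cA_b}\cS .
\]
For open $E$, the opposite inequality for the lower limit follows directly from the same theorem. Taking the whole space as $E$ gives (i), and normalizing gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{knuth}]
Let $M\otimes N$ be the matching obtained by replacing each chord of $M$ with $N$ parallel chords. We first show that
\begin{equation}\label{blowup}
\lim_{N\to\infty}N^{-2}\log Z(M\otimes N)\quad\text{exists for every }M .
\end{equation}
Groups of chords that do not interlace with each other are arranged independently. So we may assume that $M$ has $D\ge2$ chords and that its interlacing graph is connected.

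Realize $M$ by straight chords of a round disc, with no two parallel and no three concurrent. Let $v_1,\dots,v_D$ be their normals, suitably signed and ordered. The grid construction applied to the $D$ supporting lines gives a tiling of the zonogon $\sum_i[0,1]v_i$, with one vertex for each face. By connectedness, no face meets the circle in two arcs. The circle therefore corresponds to a simple closed path of edges. This path bounds a tiled region $R$, and it uses each step $v_i$ and $-v_i$ once.

On $\partial(NR)$, each level of each color occurs on exactly two edges. Thus every tiling of $NR$ has the matching $M\otimes N$, and $Z(M\otimes N)=\#\cT(NR)$ by Lemma~\ref{duality}. The regions $NR$ satisfy \ref{R1}--\ref{R2}, so Corollary~\ref{cor}(i) proves \eqref{blowup}.

Now fix $\eta>0$. We apply \eqref{coarse} with $k_0=1$ and with the groups defined by $k$ equal subintervals of $(0,1]$, where $k$ is large. The marginals of $\mu$ have bounded density, so $\mu$ does not charge the boundaries of the corresponding boxes. Hence there is a weak neighborhood $\mathcal U$ of $\mu$ with the following property. For large $n$, any two matchings with $n$ chords and with measures in $\mathcal U$ satisfy
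\[
|\log Z(M)-\log Z(M')|\le\eta n^2 .
\]

Fix a large $n_0$. Let $\widetilde M_n$ consist of $M_{n_0}\otimes\lfloor n/n_0\rfloor$, followed by as many trivial chords as are needed to reach $n$ chords. Up to a vanishing mass, $\mu_{\widetilde M_n}$ is obtained by moving the atoms of $\mu_{M_{n_0}}$ by $O(1/n_0)$. So $\mu_{\widetilde M_n}$ and $\mu_{M_n}$ both lie in $\mathcal U$ for large $n$.

By \eqref{blowup}, $n^{-2}\log Z(\widetilde M_n)$ converges. The upper and lower limits of $n^{-2}\log Z(M_n)$ thus differ by at most $2\eta$, and the limit exists. It is finite by \eqref{growth}. Two sequences with the same $\mu$ can be interlaced, so they have the same limit.

Finally, let $M^*_n$ be the matching that joins $j$ to $n+j$. The measures $\mu_{M_n^*}$ converge, so $\beta$ exists. The tilings of $N\sum_i[0,1]v_i$ are the arrangements of $M^*_D\otimes N$. Reversing the order of $N$ consecutive endpoints in each of the $D$ bundles turns this matching into $M^*_{DN}$. This takes $D\binom N2\le(DN)^2/(2D)$ exchanges. By Proposition~\ref{lift},
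\[
|\log B_{DN}-\log Z(M^*_D\otimes N)|\le C\,\frac{\log D}{D}\,(DN)^2 .
\]
We divide by $(DN)^2$ and let $N\to\infty$.
\end{proof}

\end{document}
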